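\documentclass{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\id}{\mathrm{id}}
\providecommand{\keywords}[1]{\textbf{\textit{Keywords}} #1}

\title{On high-dimensional expanders of large girth\\ whose links are the graphs $CD(k,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The components $CD(k,q)$ of the Lazebnik--Ustimenko graphs have large girth and are nearly Ramanujan. In this paper we construct simplicial complexes with both properties in every dimension. Given $d\ge 2$, an integer $g$ and a prime power $q>4d^2$, we define an explicit infinite family of $d$-dimensional flag complexes of bounded degree with no induced cycle of length $4,\dots,g-1$. Their one-dimensional links are graphs $CD(k,q)$, and they are local spectral expanders with constant $2/(\sqrt q-2d+2)$. It follows that for every $d$ there is a hyperbolic group of cohomological dimension $d$ whose cohomology with arbitrary unitary coefficients vanishes in degrees $1,\dots,d-1$. It also follows that Cohen--Macaulay edge ideals with any prescribed number of linear syzygy steps can have arbitrarily large regularity. The smallest complex in each family has order at most triply exponential in $d$, and doubly exponential order is necessary.
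\end{abstract}

\keywords{High-dimensional expanders, Girth, Algebraically defined graphs, Coset complexes, Systolic complexes, Hyperbolic groups, Property (T).}

\section{Introduction and Motivation}\label{Section_intro}

Let $X$ be a finite simplicial complex. It is \emph{pure} of dimension $d$ if all of its maximal faces, or \emph{facets}, have $d+1$ vertices. The \emph{link} of a face $\sigma$ consists of the faces $\tau$ disjoint from $\sigma$ for which $\sigma\cup\tau$ is a face. In particular, $X$ is the link of the empty face. The complex is \emph{flag} if every set of pairwise adjacent vertices is a face.

The \emph{girth} of a flag complex is the least $g\ge4$ for which its $1$-skeleton has an induced cycle of length $g$. For a triangle-free graph this is the usual girth. Links in a flag complex are induced subcomplexes, so they inherit any lower bound on the girth. Januszkiewicz and \'Swi\k{a}tkowski \cite{JS06} call a flag complex of girth at least $g$ a \emph{$g$-large} complex, and they show that girth at least $7$ is a combinatorial form of negative curvature.

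For a pure complex $Y$ of positive dimension, give each edge a weight equal to the number of facets containing it. Let $\lambda(Y)$ be the second largest eigenvalue of the resulting random walk on the vertices. If $Y$ is a $q$-regular graph, then $q\lambda(Y)$ is its second largest adjacency eigenvalue. We call $X$ a (one-sided) \emph{$\lambda$-local spectral expander} if $\lambda(Y)\le\lambda$ for every link $Y$ of positive dimension, including $Y=X$. See Lubotzky \cite{Lub} for a survey of high-dimensional expanders.

Throughout, $q$ is a power of a prime $p$. In dimension one, large girth and expansion occur together in the $q$-regular graphs $D(k,q)$ of Lazebnik and Ustimenko \cite{LU}. These graphs have girth at least $k+4$, and their connected components are all isomorphic to one graph, denoted by $CD(k,q)$; see \cite{LUW,LW}. Ustimenko conjectured the following bound. Moorhouse, Sun and Williford \cite{MSW} proved it for $k=4$, and Gupta and Taranchuk \cite{GT} proved it for $k=5,6$ and odd $q$. The general case was recently deduced from a theorem of Drinfeld.

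\begin{thm}[Yang, Cai, Zhang and Sun \cite{YCZS}]\label{Ustimenko}
For all $k\ge2$ and all $q$, the second largest eigenvalue of $CD(k,q)$ is at most $2\sqrt q$.
\end{thm}

In this paper we ask whether large girth and expansion can also occur together in higher dimensions. The two properties have so far been obtained by unrelated methods.

Local spectral expanders of bounded degree were constructed from buildings by Lubotzky, Samuels and Vishne \cite{LSV}, and as coset complexes by Kaufman and Oppenheim \cite{KO}, O'Donnell and Pratt \cite{OP}, and Grave de Peralta and Valentiner-Branth \cite{GV}. These complexes are modelled on Dynkin diagrams. For $d\ge3$ the diagrams have two non-adjacent nodes, so some link is a complete bipartite graph and the girth is $4$. In dimension two, negatively curved examples with expanding links are known; see \cite{CCKW,LMW}.

Complexes of large girth with non-zero homology in an arbitrarily high dimension were constructed by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS03,JS06} and by Haglund \cite{Hag}; see also \cite{ABJLMS,Osa}, and the related work of Otto \cite{Otto}. These constructions pass repeatedly to very large finite covers. We know of no spectral estimate for them, and of no bound on their order by a tower of exponentials of fixed height.

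Our main result gives both properties in every dimension.

\begin{thm}\label{Main_Theorem}
Let $d,m\ge2$ and let $q$ be a prime power. For every $n\ge m^d$ there is an explicit connected pure $d$-dimensional complex $X=X_d(m,n,q)$, with a $p$-group acting simply transitively on its facets, such that the following hold.
\begin{enumerate}[(i)]
\item $X$ is flag and has girth at least $m+3$.
\item Every $(d-1)$-face lies in exactly $q$ facets, and the link of every $(d-2)$-face is $CD(2m-2,q)$.
\item The links of the vertices do not depend on $n$. The number of vertices tends to infinity with $n$ and is at most $q^{(8d+8)^n}$.
\item If $q>4d^2$, then $X$ is a $\lambda$-local spectral expander with $\lambda=2/(\sqrt q-2d+2)$.
\end{enumerate}
\end{thm}

Neither $q$ nor $\lambda$ depends on the girth. The constant in (iv) is also close to optimal. If every $(d-1)$-face lies in $q$ facets and the girth tends to infinity, then the Alon--Boppana theorem, applied to the one-dimensional links, gives $\lambda\ge2\sqrt{q-1}/q-o(1)$.

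The first application is to groups. Garland \cite{Gar} showed that expansion of links forces cohomology to vanish. Vanishing in degrees $1,\dots,d-1$ for all unitary coefficients is a higher form of Kazhdan's property (T), characteristic of lattices of rank $d$; see Bader and Sauer \cite{BSa}. We show that it is compatible with negative curvature. To our knowledge, no hyperbolic examples were known for large $d$.

\begin{cor}\label{Cor_groups}
For every $d\ge2$ there is a torsion-free Gromov hyperbolic group $\Lambda$ of cohomological dimension $d$ such that $H^i(\Lambda;\cH)=0$ for every unitary representation $\cH$ of $\Lambda$ and every $1\le i\le d-1$.
\end{cor}

This corollary needs girth $7$, that is, $m=4$. The eigenvalue bound that it requires is therefore exactly the one proved in \cite{GT}.

The second application is to commutative algebra. An ideal has property $N_{2,m}$ if it is generated by quadrics and the first $m$ steps of its minimal free resolution, counting the generators, are linear. Constantinescu, Kahle and Varbaro \cite{CKV} constructed square-free monomial ideals with this property and with arbitrarily large regularity. They also proved that in the Cohen--Macaulay case the regularity is $O(\log\log N)$, where $N$ is the number of variables. We show that it is unbounded in that case too, and that their estimate is within one logarithm of the truth.

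\begin{cor}\label{Cor_ideals}
For all $m\ge2$ and $r\ge3$ there is a square-free monomial ideal $\mathcal I\subset\Q[z_1,\dots,z_N]$ with property $N_{2,m}$ such that $\Q[z_1,\dots,z_N]/\mathcal I$ is Cohen--Macaulay of regularity $r$, and $\log\log\log N=O(r\log m)$.
\end{cor}

Our approach starts from the fact that the coordinates of $D(k,q)$ are indexed by alternating words in two letters, that is, by labelled directed paths. We use $d+1$ letters and replace paths by labelled oriented \emph{trees}. Each corner of a cycle is detected by a tree. Unlike words, these trees can be joined at interior vertices, and this allows us to detect the whole cycle without adding any coordinate to the links.

Several ingredients come from earlier work. The group law is a variant of Butcher's composition law for rooted trees \cite{But}. The rule for reversing an edge is a group version of a relation in the graph coalgebras of Sinha and Walter \cite{SW}. The use of retractions onto the face stabilizers goes back to \cite{JS03,ABJLMS}. The new steps are the choice of trees and the arguments of Sections \ref{Section_cosets} and \ref{Section_girth}.

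The paper proceeds as follows. In Section \ref{Section_complexes} we define a group $G$ and its coset complex, and we identify the links. Section \ref{Section_background} states the known results that we apply. In Section \ref{Section_cosets} we describe double cosets in $G$ by equations, and in Section \ref{Section_girth} we use this description to bound the girth. Section \ref{Section_spectrum} treats the eigenvalues and proves the corollaries.

\section{The complexes \boldmath{$X_d(m,n,q)$} and their links}\label{Section_complexes}

Fix $d\ge1$, $m\ge2$ and $n\ge m^d$, and let $I=\{0,1,\dots,d\}$. A \emph{pattern} is a finite non-empty tree $T$ in which every edge is oriented and every vertex $v$ has a label $c(v)\in I$, with adjacent vertices receiving different labels. Patterns are taken up to isomorphism. A pattern is \emph{admissible} if
\begin{enumerate}
\item[(A1)] no vertex has three neighbors with the same label;
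\item[(A2)] for $0\le j\le d-1$, every subtree with at most $j+1$ different labels has at most $m^j$ vertices;
\item[(A3)] it has at most $n$ vertices.
\end{enumerate}
The case $j=0$ of (A2) holds for every pattern. The set $\cT$ of admissible patterns is finite. It is closed under taking subtrees and under changing the orientations of edges.

Let $\cG$ be the set of all functions $g:\cT\to\F_q$. If $F$ is a forest whose components lie in $\cT$, we let $g(F)$ be the product of the values of $g$ on these components, with $g(\emptyset)=1$. A map $f:V(F)\to\{1,\dots,r\}$ is \emph{monotone} if $f(v)\le f(w)$ for every edge $v\to w$. We write $F_{f,s}$ for the forest induced on $f^{-1}(s)$. Define a product on $\cG$ by
\begin{equation}\label{GroupOp}
(gh)(T)=\sum_{\substack{f:V(T)\to\{1,2\}\\ f\text{ monotone}}}g(T_{f,1})\,h(T_{f,2}).
\end{equation}
For example, writing $i$ for the one-vertex pattern with label $i$, we have
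$$
(gh)(i)=g(i)+h(i),\qquad (gh)(i\to j)=g(i\to j)+g(i)h(j)+h(i\to j).
$$

\begin{lem}\label{Lem_group}
The set $\cG$ is a group of order $q^{|\cT|}$, whose identity $\id$ is the zero function on $\cT$. For every forest $F$ with admissible components,
\begin{equation}\label{Product}
(g_1\cdots g_r)(F)=\sum_{\substack{f:V(F)\to\{1,\dots,r\}\\ f\text{ monotone}}}\ \prod_{s=1}^r g_s(F_{f,s}).
\end{equation}
\end{lem}

\begin{proof}
Both sides of (\ref{GroupOp}) are multiplicative over components, so (\ref{GroupOp}) also holds for forests. Applying it repeatedly, we obtain (\ref{Product}) for every bracketing of $g_1\cdots g_r$. Hence the product is associative. The function $\id$ vanishes on every non-empty forest, so it is an identity. Finally, $(gh)(T)-g(T)-h(T)$ depends only on the values of $g$ and $h$ on patterns smaller than $T$. Given $g$, we can therefore solve $gh=\id$ by induction on the order of $T$.
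\end{proof}

For $i\in I$ and $a\in\F_q$, let $u_i(a)\in\cG$ take the value $a$ on the one-vertex pattern $i$ and the value $0$ on all other patterns. A pattern whose labels are all equal has one vertex, so $u_i(a)u_i(b)=u_i(a+b)$. For $J\subseteq I$, put
$$
U_i=\{u_i(a):a\in\F_q\},\qquad G_J=\langle U_i:i\in J\rangle,\qquad G=G_I.
$$
Define $\rho_J(g)\in\cG$ to agree with $g$ on the patterns whose labels all lie in $J$, and to vanish on the other patterns.

\begin{lem}\label{Lem_retract}
The map $\rho_J$ is a homomorphism from $G$ onto $G_J$ which fixes $G_J$ pointwise, and $\rho_J\rho_K=\rho_{J\cap K}$. An element of $G$ lies in $G_J$ if and only if it vanishes on every pattern having a label outside $J$. In particular, $G_J\cap G_K=G_{J\cap K}$.
\end{lem}

\begin{proof}
If all labels of $T$ lie in $J$, then applying $\rho_J$ to $g$ and $h$ does not change (\ref{GroupOp}). Otherwise it makes every term zero. Thus $\rho_J$ is an endomorphism of $\cG$. It fixes $U_i$ for $i\in J$ and kills $U_i$ for $i\notin J$. So $G_J$ is both the image of $G$ and the set of elements of $G$ fixed by $\rho_J$. The remaining claims follow from the definition of $\rho_J$.
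\end{proof}

\begin{lem}\label{Lem_reverse}
Let $h\in G$, $h\ne\id$, and let $T$ be a pattern of least order with $h(T)\ne0$. Then $h(T')\ne0$ for every pattern $T'$ obtained from $T$ by changing orientations.
\end{lem}

\begin{proof}
Write $h=u_{i_1}(a_1)\cdots u_{i_r}(a_r)$. By (\ref{Product}),
\begin{equation}\label{Count}
h(F)=\sum_f\ \prod_{v\in V(F)}a_{f(v)},
\end{equation}
where $f$ runs over the monotone maps with $i_{f(v)}=c(v)$ for all $v$. It is enough to treat the case in which $T'$ is obtained by reversing one edge. Let $F$ be the forest obtained by deleting this edge. The ends of the edge have different labels, so every map $f$ in (\ref{Count}) takes different values on them. Hence $f$ is monotone for exactly one of $T$ and $T'$, and $h(T)+h(T')=h(F)$. By the choice of $T$ we have $h(F)=0$, so $h(T')=-h(T)$.
\end{proof}

We now define $X=X_d(m,n,q)$. Its vertices of \emph{type} $i$ are the cosets $gG_{I\setminus\{i\}}$ with $g\in G$, and a set of vertices is a face if these cosets have a common element. Every $g\in G$ lies in exactly one vertex of each type, and the intersection of these $d+1$ vertices is $gG_\emptyset=\{g\}$. So $X$ is pure of dimension $d$, and $G$ acts simply transitively on the facets. The facets corresponding to $g$ and $gu_i(a)$ share a vertex, so $X$ is connected. We abbreviate $X_d(m,m^d,q)$ to $X_d(m,q)$.

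\begin{lem}\label{Lem_links}
Every $(d-1)$-face of $X$ lies in exactly $q$ facets. For $1\le j\le d-1$, every $j$-dimensional link in $X$ is isomorphic to $X_j(m,q)$.
\end{lem}

\begin{proof}
After a translation, a non-empty face has the form $\{G_{I\setminus\{i\}}:i\notin J\}$ with $J\ne I$. The intersection of its vertices is $G_J$. The vertices of its link are the vertices $v$ of type $i\in J$ that meet $G_J$. By Lemma \ref{Lem_retract}, the map $v\mapsto v\cap G_J$ identifies the link with the complex of cosets of the subgroups $G_{J\setminus\{i\}}$ in $G_J$. If $|J|=1$, this complex consists of $q$ points.

Suppose that $|J|=j+1\ge2$. Up to renaming the labels, the admissible patterns with labels in $J$ are exactly the admissible patterns for the parameters $(j,m,m^j)$. Restriction of functions to these patterns is a homomorphism that preserves the generators, and it is injective on $G_J$ by Lemma \ref{Lem_retract}. It therefore identifies $G_J$ with the group that defines $X_j(m,q)$.
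\end{proof}

Recall that $D(k,q)$ is the bipartite graph whose points $(p_1,\dots,p_k)$ and lines $[\ell_1,\dots,\ell_k]$ range over $\F_q^k$, with adjacency given by the first $k-1$ of the equations
\begin{equation}\label{Dkq}
p_2+\ell_2=p_1\ell_1,\qquad p_3+\ell_3=p_1\ell_2,\qquad
p_i+\ell_i=\begin{cases}p_1\ell_{i-2},& i\equiv2,3\pmod4,\\ p_{i-2}\ell_1,& i\equiv0,1\pmod4,\end{cases}\quad(i\ge4);
\end{equation}
see \cite[Sec.\ 6.1]{LW}. Descriptions of this graph by cosets are known, see for example \cite{YCZS}. We verify the one that we need.

\begin{lem}\label{Lem_CD}
The graph $X_1(m,q)$ is isomorphic to $CD(2m-2,q)$.
\end{lem}

\begin{proof}
Call the two labels $x$ and $y$. By (A1), the admissible patterns are the alternating paths with at most $m$ vertices, oriented arbitrarily. Let $R$ be the quotient of the free algebra $\F_q\langle x,y\rangle$ by $x^2$, $y^2$ and all words of length greater than $m$. Let $H$ be the group of elements of $R$ with constant term $1$. We identify a non-empty alternating word $w$ with the directed path that spells it. By (\ref{GroupOp}), the map $g\mapsto1+\sum_wg(w)w$ is a homomorphism $G\to H$, and it is injective by Lemma \ref{Lem_reverse}. It sends the two generating subgroups to $1+\F_qx$ and $1+\F_qy$. So $X_1(m,q)$ is the component through the identity of the graph of cosets of these two subgroups in $H$.

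Each coset of $1+\F_qy$ contains a unique element $P=1+\sum P_ww$ with $P_y=0$. Each coset of $1+\F_qx$ contains a unique $L=1+\sum L_ww$ with $L_x=0$. The two cosets meet if and only if $P(1+by)=L(1+ax)$ for some $a,b$, and this forces $a=P_x$ and $b=L_y$. Put $(p_w,\ell_w)=(P_w,-L_w)$ if $w$ ends in $x$, and $(p_w,\ell_w)=(-P_w,L_w)$ if $w$ ends in $y$. Comparing the coefficients of the words of length at least $2$, we obtain the adjacency relations
$$
p_{wx}+\ell_{wx}=p_x\ell_w,\qquad p_{wy}+\ell_{wy}=p_w\ell_y.
$$
The equations for $xy$ and $yx$ have the same right-hand side. Hence the vertices whose $xy$- and $yx$-coordinates agree form a union of components, and this union contains the cosets of the identity. On it, give the index $1$ to $p_x$ and $\ell_y$, and the index $2$ to $xy$ and $yx$. For $3\le j\le m$, give the indices $2j-3$ and $2j-2$ to the words of length $j$ that begin with $x$ and with $y$, respectively. The relations then become (\ref{Dkq}) with $k=2m-2$.
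\end{proof}

\begin{lem}\label{Lem_size}
The number of vertices of $X_d(m,n,q)$ is at most $q^{(8d+8)^n}$, and it tends to infinity with $n$.
\end{lem}

\begin{proof}
The number of vertices is $(d+1)|G|/|G_{I\setminus\{0\}}|$. The denominator does not depend on $n$. Considering the one-vertex coordinates, we see that it is at least $q^d\ge d+1$. There are at most $4^{s-1}$ trees on $s$ vertices, so
$$
|\cT|\le\sum_{s=1}^n4^{s-1}2^{s-1}(d+1)^s\le(8d+8)^n.
$$
This gives the upper bound.

Let $C_s$ be the directed path whose labels are $0,1,\dots,d$, repeated $s$ times. For $j<d$, a subpath with at most $j+1$ labels has at most $j+1\le m^j$ vertices. So $C_s$ is admissible whenever $s(d+1)\le n$. For $g=u_0(1)\cdots u_d(1)$, formula (\ref{Count}) gives $(g^s)(C_s)=1$. Thus the order of $g$ exceeds $n/(d+1)$, and $|G|\to\infty$.
\end{proof}

Lemmas \ref{Lem_links}, \ref{Lem_CD} and \ref{Lem_size} prove parts (ii) and (iii) of Theorem \ref{Main_Theorem}.

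\section{Background on links and cohomology}\label{Section_background}

The results in this section are used only in Section \ref{Section_spectrum}.

\begin{thm}[Oppenheim \cite{Opp}]\label{Trickle}
Let $Y$ be a finite connected pure complex of dimension at least $2$, and let $s>1$. If the link $L$ of every vertex satisfies $\lambda(L)\le1/s$, then $\lambda(Y)\le1/(s-1)$.
\end{thm}

\begin{thm}[Garland \cite{Gar}, Ballmann and \'Swi\k{a}tkowski \cite{BSw}]\label{Garland}
Let $Y$ be a finite connected pure complex of dimension $d$, and let $1\le i\le d-1$. Suppose that the link $L$ of every $(i-1)$-face satisfies $\lambda(L)<1/(i+1)$. Then $H^i(Y;\cH)=0$ for the local system defined by any unitary representation $\cH$ of $\pi_1(Y)$.
\end{thm}

\begin{thm}[Januszkiewicz and \'Swi\k{a}tkowski {\cite[Th.\ 2.1 and Th.\ 4.1]{JS06}}]\label{Systolic}
Let $Y$ be a finite connected flag complex of girth at least $7$. Then the universal cover of $Y$ is contractible, and $\pi_1(Y)$ is Gromov hyperbolic.
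\end{thm}

The \emph{Stanley--Reisner ideal} $\mathcal I_Y$ of a complex $Y$ on $N$ vertices is generated by the square-free monomials corresponding to the non-faces of $Y$. We write $\Q[Y]=\Q[z_1,\dots,z_N]/\mathcal I_Y$. In the next theorem, part (1) is Reisner's criterion and part (2) follows from Hochster's formula; see \cite[Ch.\ 5]{BH}. Part (3) is due to Eisenbud, Green, Hulek and Popescu \cite[Th.\ 2.1]{EGHP}.

\begin{thm}\label{SR}
Let $Y$ be a finite flag complex of dimension $d$.
\begin{enumerate}[(1)]
\item $\Q[Y]$ is Cohen--Macaulay if and only if $\widetilde H_i(L;\Q)=0$ for every link $L$ and every $i<\dim L$.
\item If $\widetilde H_d(Y;\Q)\ne0$, then $\Q[Y]$ has regularity $d+1$.
\item $\mathcal I_Y$ has property $N_{2,m}$ if and only if $Y$ has girth at least $m+3$.
\end{enumerate}
\end{thm}

\section{Double cosets of the group \boldmath{$G$}}\label{Section_cosets}

Two cosets $xG_J$ and $yG_K$ meet if and only if $x^{-1}y\in G_JG_K$. We now show that this condition is given by the vanishing of certain coordinates. A \emph{$(J,K)$-path} in a pattern is a directed path that starts at a vertex with label outside $J$ and ends at a vertex with label outside $K$. It may consist of a single vertex.

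\begin{lem}\label{Lem_double}
Let $J,K\subseteq I$ and $g\in G$. Then $g\in G_JG_K$ if and only if $g(T)=0$ for every admissible pattern $T$ that contains a $(J,K)$-path.
\end{lem}

\begin{proof}
Let $Z$ be the set of elements of $G$ that vanish on all such patterns. We first show that $G_JZG_K\subseteq Z$. Let $x\in G_J$, $z\in Z$ and $y\in G_K$, and let $T$ contain a $(J,K)$-path from $a$ to $b$. Suppose that a monotone map $f:V(T)\to\{1,2,3\}$ contributes a non-zero term to $(xzy)(T)$ in (\ref{Product}). By Lemma \ref{Lem_retract}, $f(a)\ne1$ and $f(b)\ne3$. So $f$ equals $2$ along the whole path. One component of $T_{f,2}$ then contains the path, and $z$ vanishes on this component, a contradiction. Hence $xzy\in Z$. Since $\id\in Z$, we conclude that $G_JG_K\subseteq Z$.

Conversely, let $g\in Z$. Put
$$
g'=\rho_J(g)^{-1}g,\qquad h=g'\rho_K(g')^{-1}.
$$
Then $h\in Z$ and $\rho_K(h)=\id$. Also $\rho_J(g')=\id$, and $\rho_J$ commutes with $\rho_K$, so $\rho_J(h)=\id$. Suppose that $h\ne\id$, and let $T$ be a pattern of least order with $h(T)\ne0$. Since $\rho_J(h)=\rho_K(h)=\id$, the pattern $T$ has a vertex $a$ with label outside $J$ and a vertex $b$ with label outside $K$. Orient the path between them from $a$ to $b$. By Lemma \ref{Lem_reverse}, $h$ does not vanish on the resulting pattern, contrary to $h\in Z$. Thus $h=\id$, and $g=\rho_J(g)\rho_K(g')\in G_JG_K$.
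\end{proof}

\section{Girth of the complexes \boldmath{$X_d(m,n,q)$}}\label{Section_girth}

The following lemma is the heart of the paper. We choose one pattern for each factor of a product and join these patterns in a chain. The labels at the joints make the chain admissible, and they also force all but one of the terms in (\ref{Product}) to vanish.

\begin{lem}\label{Lem_chain}
Let $1\le r\le m$ and $J_0,\dots,J_{r+1}\subseteq I$. Suppose that
$$
g_s\in G_{J_s}\quad\text{and}\quad g_s\notin G_{J_{s-1}}G_{J_{s+1}}\qquad(1\le s\le r).
$$
Then $g_1g_2\cdots g_r\notin G_{J_0}G_{J_{r+1}}$.
\end{lem}

\begin{proof}
We may assume that $r\ge2$. By Lemma \ref{Lem_double}, for each $s$ there is an admissible pattern that contains a $(J_{s-1},J_{s+1})$-path and on which $g_s$ does not vanish. Let $T_s$ be such a pattern of least order. Let $P_s$ be such a path in it, running from $a_s$ to $b_s$. Since $g_s\in G_{J_s}$, all labels of $T_s$ lie in $J_s$.

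Form a tree $T$ from the disjoint union of $T_1,\dots,T_r$ by adding the edges $b_s\to a_{s+1}$ for $1\le s<r$. The only vertices outside $T_s$ with a neighbor in $T_s$ are $b_{s-1}$ and $a_{s+1}$, when they exist. Their labels lie outside $J_s$. Therefore
\begin{equation}\label{Joint}
\text{a vertex outside $T_s$ with a neighbor in $T_s$ has a label that does not occur in $T_s$.}
\end{equation}
In particular, $T$ is a pattern.

We check that $T$ is admissible. A vertex of $T_s$ has gained at most two neighbors. By (\ref{Joint}) their labels differ from those of its old neighbors, so (A1) holds. Subtrees contained in a single $T_s$ satisfy (A2). Let $S$ be any other subtree, and suppose that it has at most $j+1$ labels, where $1\le j\le d$. If $S$ meets $T_s$, then $S\cap T_s$ is a subtree of $T_s$. Moreover, $S$ is connected, so it contains a vertex outside $T_s$ with a neighbor in $T_s$. By (\ref{Joint}), the tree $S\cap T_s$ has at most $j$ labels, and hence at most $m^{j-1}$ vertices. Summing over $s$, we get
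$$
|V(S)|\le r\,m^{j-1}\le m^j.
$$
This proves (A2). Taking $S=T$ and $j=d$ gives (A3), because $n\ge m^d$.

We now compute $(g_1\cdots g_r)(T)$. Suppose that a monotone map $f$ contributes a non-zero term to (\ref{Product}). Then $c(v)\in J_{f(v)}$ for every vertex $v$. In particular,
$$
f(a_{s+1})\ne s\quad\text{and}\quad f(b_s)\ne s+1\qquad(1\le s<r).
$$
The paths $P_s$ and the new edges form a directed path from $a_1$ to $b_r$, so
$$
1\le f(a_1)\le f(b_1)\le f(a_2)\le\dots\le f(a_r)\le f(b_r)\le r.
$$
Induction from the left gives $f(a_s)\ge s$, and induction from the right gives $f(b_s)\le s$. Thus $f$ equals $s$ on $P_s$, for every $s$.

Let $T_s'$ be the component of $T_{f,s}$ that contains $P_s$. It contains neither $b_{s-1}$ nor $a_{s+1}$, so it is a subtree of $T_s$. Since the term is non-zero, $g_s(T_s')\ne0$. The minimality of $T_s$ now gives $T_s'=T_s$. Hence the only map that can contribute is the one equal to $s$ on $T_s$ for all $s$. This map is monotone, and so
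$$
(g_1\cdots g_r)(T)=\prod_{s=1}^rg_s(T_s)\ne0.
$$
The path from $a_1$ to $b_r$ is a $(J_0,J_{r+1})$-path, so Lemma \ref{Lem_double} completes the proof.
\end{proof}

\begin{lem}\label{Lem_flag}
The complex $X$ is flag.
\end{lem}

\begin{proof}
Let $v_1,\dots,v_t$ be pairwise intersecting cosets of $G_{J_1},\dots,G_{J_t}$. We show by induction on $t$ that they have a common element. After a translation, we may assume that $v_s=G_{J_s}$ for $s<t$. The element $g=h\rho_{J_t}(h)^{-1}$ is the same for all $h\in v_t$, and it lies in $v_t$. Given $s<t$, choose $h\in v_t\cap G_{J_s}$. Then $\rho_{J_t}(h)\in G_{J_s}$, and so $g\in G_{J_s}$. Thus $g$ lies in all $t$ cosets.
\end{proof}

\begin{lem}\label{Lem_girth}
The complex $X$ has girth at least $m+3$.
\end{lem}

\begin{proof}
Suppose that $v_0,v_1,\dots,v_{r+1}$ is an induced cycle, where $2\le r\le m$ and $v_s$ is a coset of $G_{J_s}$. Choose $x_s\in v_s\cap v_{s+1}$ for $0\le s\le r$. For $1\le s\le r$, put $g_s=x_{s-1}^{-1}x_s\in G_{J_s}$. The vertices $v_{s-1}=x_{s-1}G_{J_{s-1}}$ and $v_{s+1}=x_sG_{J_{s+1}}$ are distinct and non-adjacent, so they are disjoint. This means that $g_s\notin G_{J_{s-1}}G_{J_{s+1}}$. By Lemma \ref{Lem_chain},
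$$
x_0^{-1}x_r=g_1\cdots g_r\notin G_{J_0}G_{J_{r+1}}.
$$
So $v_0=x_0G_{J_0}$ and $v_{r+1}=x_rG_{J_{r+1}}$ are disjoint, although they are adjacent on the cycle. This is a contradiction.
\end{proof}

Lemmas \ref{Lem_flag} and \ref{Lem_girth} prove part (i) of Theorem \ref{Main_Theorem}.

\section{Spectrum of the links}\label{Section_spectrum}

\subsection{The eigenvalue bound}

\begin{lem}\label{Lem_spectrum}
Suppose that $\lambda(CD(2m-2,q))\le1/s$, where $s>d\ge2$. Then every link $Y$ in $X$ of dimension $j\ge1$ satisfies
$$
\lambda(Y)\le\frac1{s-j+1}.
$$
Furthermore, $H^i(Y;\cH)=0$ for $1\le i\le j-1$ and every unitary representation $\cH$ of $\pi_1(Y)$.
\end{lem}

\begin{proof}
By Lemma \ref{Lem_links}, all links of positive dimension are connected. By Lemma \ref{Lem_CD}, the bound holds for $j=1$. It follows for all $j\le d$ by induction, using Theorem \ref{Trickle}. The link $L$ of an $(i-1)$-face of $Y$ is a link in $X$ of dimension $j-i$. Hence
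$$
\lambda(L)\le\frac1{s-j+i+1}<\frac1{i+1},
$$
and Theorem \ref{Garland} applies.
\end{proof}

If $q>4d^2$, then Theorem \ref{Ustimenko} allows us to take $s=\sqrt q/2$. This gives part (iv) and completes the proof of Theorem \ref{Main_Theorem}.

Theorem \ref{Ustimenko} is what makes $q$ and $\lambda$ independent of the girth. If $q$ is allowed to depend on $m$, it can be replaced by the following elementary estimate. The argument is due to Ershov, Jaikin-Zapirain and Kassabov \cite{EJ,EJK}.

\begin{lem}\label{Lem_elementary}
Let $\varepsilon_1=0$ and $\varepsilon_{c+1}=(\varepsilon_c+1/p)^{1/2}$. Then $\lambda(CD(2m-2,q))\le\varepsilon_m$. For fixed $m$, this bound tends to $0$ as $p\to\infty$.
\end{lem}

\begin{proof}
Let $G=\langle U_0,U_1\rangle$ be the group defining $X_1(m,q)$. By the proof of Lemma \ref{Lem_CD}, it is a $p$-group of nilpotency class at most $m$. We claim that $|\langle u,v\rangle|\le\varepsilon_c\|u\|\|v\|$ whenever $u$ is fixed by $U_0$ and $v$ is fixed by $U_1$, in a unitary representation that has no invariant vectors and whose image has class at most $c$. The lemma is the case $c=m$, applied to the functions on $G$ with mean zero.

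By the Cauchy--Schwarz inequality it suffices to consider a non-trivial irreducible representation $V$. If $\dim V=1$, then $u=0$ or $v=0$. This settles the case $c=1$. Otherwise $D=\dim V\ge p$, and we may assume that $\|u\|=\|v\|=1$. Let $G$ act by conjugation on the operators on $V$ of trace zero. By Schur's lemma, this representation has no invariant vectors and its image has class at most $c-1$. The operators $uu^*-D^{-1}\mathrm{Id}$ and $vv^*-D^{-1}\mathrm{Id}$ have Hilbert--Schmidt norm at most $1$, and they are fixed by $U_0$ and $U_1$, respectively. Their inner product is $|\langle u,v\rangle|^2-1/D$. By induction it is at most $\varepsilon_{c-1}$, which proves the claim.
\end{proof}

Thus the existence, for all $d$, $g$ and $\lambda>0$, of infinite bounded-degree families of $d$-dimensional $\lambda$-local spectral expanders of girth at least $g$ does not depend on Theorem \ref{Ustimenko}.

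\subsection{Proofs of the corollaries}

\begin{lem}\label{Lem_top}
We have $H_d(X;\Q)\ne0$.
\end{lem}

\begin{proof}
Orient each facet by the order of its types. Choose a non-zero function $\phi:\F_q\to\Q$ whose values sum to zero. Give the facet corresponding to $g\in G$ the coefficient $\prod_{i\in I}\phi(g(i))$. This chain is non-zero, since the one-vertex coordinates map $G$ onto $\F_q^{d+1}$. The facets through a given $(d-1)$-face correspond to a coset $gU_i$. On this coset the coordinate of the pattern $i$ runs through $\F_q$, and the other one-vertex coordinates are constant. So the chain is a cycle, and there are no boundaries in dimension $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_groups}]
Take an odd prime power $q>4d^2$, and let $X=X_d(4,q)$ and $\Lambda=\pi_1(X)$. The complex $X$ is flag of girth at least $7$. By Theorem \ref{Systolic}, $\Lambda$ is hyperbolic and $X$ is a finite classifying space for it. So $\Lambda$ is torsion-free, and its cohomological dimension is $d$ by Lemma \ref{Lem_top}. By \cite{GT} we have $\lambda(CD(6,q))\le2/\sqrt q$. Lemma \ref{Lem_spectrum} now gives $H^i(\Lambda;\cH)=H^i(X;\cH)=0$ for $1\le i\le d-1$.
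\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_ideals}]
Let $d=r-1$, choose a prime $q$ with $4d^2<q<8d^2$, and let $X=X_d(m,q)$ and $\mathcal I=\mathcal I_X$. All links of positive dimension are connected. By Theorem \ref{Ustimenko} and Lemma \ref{Lem_spectrum} with trivial coefficients, the reduced rational homology of every link vanishes below its dimension. The three algebraic claims now follow from Theorem \ref{SR} and Lemmas \ref{Lem_flag}, \ref{Lem_girth} and \ref{Lem_top}. Finally, Lemma \ref{Lem_size} gives $\log N\le(8d+8)^{m^d}\log q$.
\end{proof}

\section{Final Remarks}\label{Section_Finalremarks}

We have not determined the least order of a complex of given dimension and girth. The following Moore-type count, similar in spirit to the upper bound in \cite{CKV}, shows that the order must be at least doubly exponential in $d$ when $q\ge4$.

\begin{lem}
Let $Y$ be a finite pure $d$-dimensional flag complex of girth at least $5$ in which every $(d-1)$-face lies in at least $q$ facets. Then $Y$ has more than $((q-1)/2)^{2^d}$ vertices.
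\end{lem}

\begin{proof}
Let $h_d=2^{d+1}((q-1)/2)^{2^d}$. We show by induction that every vertex $x$ is non-adjacent to at least $h_d$ other vertices. This is clear for $d=0$. For $d\ge1$, the links of the vertices satisfy the hypotheses in dimension $d-1$. So $x$ has at least $h_{d-1}$ neighbors $y$, and each $y$ has at least $h_{d-1}$ neighbors $z\ne x$ that are not adjacent to $x$. There is no induced $4$-cycle, so the common neighbors of $x$ and $z$ are pairwise adjacent, and there are at most $d$ of them. The number of vertices $z$ is therefore at least $h_{d-1}^2/d\ge h_d$.
\end{proof}

The complexes $X_d(m,q)$ have at most triply exponential order, so a gap of one exponential remains.

Lemma \ref{Lem_chain} holds for arbitrary sets $J_s$, although we used it only for complements of single labels. In this generality it shows that $G$ has no coset cycles of length at most $m+2$ in the sense of Otto \cite{Otto}. Taking $q=2$ gives such a group, generated by $d+1$ involutions, of order at most $2^{(8d+8)^{m^d}}$.

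We close with two questions. The one-dimensional links of $X_d(m,n,q)$ have girth at least $2m+2$. Does the whole complex have girth at least $2m+2$ as well? And are the hyperbolic groups of Corollary \ref{Cor_groups} residually finite?

\end{document}
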